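\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\C}{\ensuremath{\mathbb{C}}}
\newcommand{\p}{\partial}
\newcommand{\Rr}{{\mathcal R}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\g}{{\mathfrak g}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}
\title[Quantization of normal Poisson surfaces]
{Deformation quantization of normal Poisson surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a complex affine surface $X$ with a Poisson bracket, we ask whether its algebra of functions admits a deformation quantization. We prove that it does if $X$ is normal, with no restriction on the singularities or on the bracket, and also if $X$ is seminormal and Cohen--Macaulay. We construct a reduced surface for which it does not. The existence proof uses formal frames to glue local star products on a resolution of $X$ without deforming the divisor of zeros of the bracket.
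\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a commutative algebra over $\C$ with a Poisson bracket $\{\cdot,\cdot\}$. A deformation quantization of $A$ is an associative $\C[[\nu]]$-bilinear product on $A[[\nu]]$ with unity $1$ which has the form
\[
 f\ast g = fg+\sum_{r \geq 1} \nu^r C_r(f,g),
\]
where $C_r:A\times A\to A$ are bilinear and $C_1(f,g)-C_1(g,f)=\{f,g\}$ (see \cite{BFFLS}; we omit the factor $i$). We call it a star product if the $C_r$ are bidifferential operators. The operators of left and right multiplication by $f$ with respect to $\ast$ will be written $L_f$ and $R_f$.

Kontsevich's theorem \cite{K} provides a star product on every smooth affine Poisson variety (see \cite{K2}, \cite{Y}). Mathieu showed in \cite{M} that there are finite-dimensional Poisson algebras with no deformation quantization. This raised the problem of deciding which singular Poisson varieties can be quantized (see the survey \cite{S}).

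Every Poisson bracket on a reduced curve is zero, so the problem begins with surfaces. Quantizations are known for toric varieties \cite{F} and for Jacobian brackets on surfaces in $\C^3$ (see \cite{EG}). If the singularities of a surface are rational, one can quantize its minimal resolution $Y$ by the methods of \cite{K2}, \cite{Y} and take global sections. As far as we know, the case of a general normal surface has remained open. The difficulty is that $H^1(Y,\Oo_Y)\neq0$ for a nonrational singularity. This space contains the obstructions to lifting functions to a quantization of $Y$.

In this paper we prove that {\it every normal affine Poisson surface admits a deformation quantization}. We extend this result to seminormal Cohen--Macaulay surfaces, and show by an example that it fails for reduced surfaces in general.

The local part of the proof rests on an idea of Karabegov \cite{Kar}. A star product is controlled by the multiplication operators of a frame, because a differential operator on a dense open set extends to the whole manifold as soon as its value at $1$ and its commutators with a frame do. Let $\psi$ be a local equation of the divisor $D$ where the bracket vanishes. We use this idea to describe all local star products for which the operators $\psi^{-1}C_r$ extend across $D$. As in the examples of \cite{Kar}, a quotient of two multiplication operators, here $R_\psi^{-1}L_\psi$, then also extends across $D$. We extract from it an invariant which makes sense even if $D$ is singular and nonreduced. Once this invariant is normalized, the obstructions to gluing and to lifting lie in spaces which vanish on a resolution.

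A commutative curve with an automorphism is a familiar ingredient of noncommutative surfaces (see \cite{ATV}, \cite{VdB}, \cite{R}), and the automorphism used below is closely related to the modular automorphism of \cite{D}. We do not claim that the products obtained on singular surfaces are bidifferential. Reduced surfaces which have only one of the two properties, seminormality and the Cohen--Macaulay property, are not covered by our results.

\section{Examples of singular Poisson surfaces}\label{S:examples}

In this section we describe a normal surface outside the classes listed above and a reduced surface which will serve as a counterexample.

\medskip

\noindent{\bf Example 1.}

\medskip

Let $\Sigma$ be a smooth projective curve of genus $\gamma\geq2$ with the canonical bundle $K_\Sigma$, and let $L$ be a line bundle on $\Sigma$ of degree at least $2\gamma+1$. The algebra
\[
 A=\bigoplus_{k\geq0}H^0(\Sigma,L^k)
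\]
defines a normal cone whose minimal resolution $Y$ is the total space of $L^{-1}$. We have $\dim H^1(Y,\Oo_Y)=\gamma$, so the singularity is neither rational nor toric. Since $K_\Sigma$ is not a power of $L$, it is not Gorenstein and hence is not a complete intersection. The Poisson brackets on $A$ form the infinite-dimensional space $\bigoplus_k H^0(\Sigma,K_\Sigma^{-1}\otimes L^k)$. By Theorem \ref{T:main} below, all of them can be quantized.

\medskip

\noindent{\bf Example 2.}

\medskip

Equip $\C[x,y]$ with the standard symplectic bracket and set
\[
 A=\{(a,b)\in\C[x,y]\times\C[x,y] : a(0)=b(0),\ da(0)=db(0)=0\}.
\]
This is a Poisson subalgebra of finite codimension. It is therefore the algebra of functions on a reduced affine Poisson surface with two components. The following theorem will be proved in Section \ref{S:counter}.

\begin{theorem}\label{T:counter}
The Poisson algebra from Example 2 admits no deformation quantization.
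\end{theorem}

\section{Formal frames and star products trivial on a divisor}\label{S:frames}

By a chart we mean an irreducible smooth affine surface $U$ which admits a frame, that is, two functions $x,y$ whose differentials are linearly independent at each point. We will also need parameters, so we set
\[
 \Rr=\Oo(U)[t_1,\ldots,t_N],\qquad N\geq0,
\]
and assume that all operators are linear over $\C[t_1,\ldots,t_N]$. Fix a nonzero Poisson bracket
\[
 \{f,g\}=\psi\,(\p_yf\,\p_xg-\p_xf\,\p_yg),\qquad \psi\in\Rr .
\]
Its values generate the ideal $I=\psi\Rr$, which does not depend on the frame. Applying a differential or bidifferential operator to monomials in $x,y$, we see that it takes values in $I$ if and only if its coefficients lie in $I$.

\begin{lemma}\label{L:frame}
Let $a\in\Rr$ and let $P,Q$ be differential operators such that $[P,y]=[Q,x]$. There is a unique differential operator $B$ with
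\[
 [B,x]=P,\qquad [B,y]=Q,\qquad B1=a.
\]
If $a\in I$ and $P,Q$ take values in $I$, then $B$ takes values in $I$.
\end{lemma}
\begin{proof}
Identify the operator $\sum b_{kl}\p_x^k\p_y^l$ with the polynomial $\sum b_{kl}\xi^k\eta^l$. The commutators with $x$ and $y$ become $\p/\p\xi$ and $\p/\p\eta$, and the value at $1$ is the constant term. The first statement is thus the Poincar\'e lemma for polynomials. Each coefficient of $B$ is a rational multiple of $a$ or of a coefficient of $P$ or $Q$, which gives the second statement.
\end{proof}

The second statement is the extension criterion \cite[Lemma 1]{Kar} for the operator $\psi^{-1}B$ on the dense open set where $\psi\neq0$.

We call a star product $I$-trivial if all $C_r$, $r\geq1$, take values in $I$. We call a formal differential operator $T=1+\nu T_1+\ldots$ $I$-trivial if all $T_r$, $r \geq 1$, take values in $I$ and annihilate $1$. Such operators form a group, which acts on the $I$-trivial star products by the formula
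\[
 f\ast^Tg=T(T^{-1}f\ast T^{-1}g).
\]
We first construct $I$-trivial star products with separation of variables in the sense of \cite{CMP}, with $x$ and $y$ in place of $z$ and $\bar z$.

\begin{lemma}\label{L:model}
For each $w=1+\nu w_1+\ldots\in\Rr[[\nu]]$ there is a unique star product $\ast_w$ such that
\[
 L_x=x,\qquad R_y=y,\qquad y\ast_wx-x\ast_wy=\nu\psi w.
\]
It is $I$-trivial, and its operator $C_r$ depends only on $\psi$ and $w_1,\ldots,w_{r-1}$.
\end{lemma}
\begin{proof}
Set $c=\psi w$. Given a formal differential operator $\hat y=y+\nu B_1+\ldots$ which commutes with $y$, put
\[
 \hat f=\sum_{k\geq0}\frac1{k!}\,(\p_y^kf)\,(\hat y-y)^k,\qquad f\in\Rr[[\nu]].
\]
For $f=x^ay^b$ we have $\hat f=x^a\hat y^b$. Consider the equations
\begin{equation}\label{E:yhat}
 [\hat y,x]=\nu\hat c,\qquad[\hat y,y]=0,\qquad\hat y1=y.
\end{equation}
The coefficient at $\nu^r$ of $\nu\hat c$ commutes with $y$ and involves only the $B_j$ with $j<r$. It takes values in $I$ if these $B_j$ do. By Lemma \ref{L:frame} and induction, (\ref{E:yhat}) has a unique solution, and all $B_r$ take values in $I$. Moreover, $B_1=\psi\p_x$ and $B_r$ depends only on $\psi,w_1,\ldots,w_{r-1}$.

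Define $f\ast_wg=\hat fg$. All the required properties except associativity follow from (\ref{E:yhat}). The coefficients of the associator of $f,g,h$ are universal polynomials in the derivatives of $f,g,h$ and of the coefficients of $c$. Every finite jet is the jet of a polynomial, so it suffices to prove associativity on $\C[x,y][[\nu]]$.

In that case let $\mathcal L$ be the space of all operators $\hat f$. It is stable under left multiplication by $x$ and right multiplication by $\hat y$. We have
\[
 \hat y\,x^a\hat y^b=x^a\hat y^{b+1}+\nu\sum_{i=0}^{a-1}x^i\,\hat c\,x^{a-1-i}\hat y^b .
\]
Hence, if $\mathcal L$ is closed under composition modulo $\nu^m$, then it is stable under left multiplication by $\hat y$ modulo $\nu^{m+1}$, and so is closed under composition modulo $\nu^{m+1}$. Since $\hat f1=f$, it follows that $\hat f\hat g=\widehat{f\ast_wg}$, which is associativity.

Now let $\ast$ be any star product with the three stated properties and put $\hat y=L_y$. This operator commutes with $R_y=y$. The equality $L_f=\hat f$ holds for $f=x^ay^b$, and therefore for all $f$, since both sides are differential in $f$. Thus $\hat y$ satisfies (\ref{E:yhat}) and $\ast=\ast_w$.
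\end{proof}

The construction of $\ast_w$ commutes with restriction to smaller charts and with specialization of the parameters.

\begin{lemma}\label{L:normal}
Every $I$-trivial star product can be uniquely written as $\ast_w^T$, where $T$ is an $I$-trivial operator with $Tx=x$ and $Ty=y$. The operator $T$ is determined modulo $\nu^{m+1}$ by the product modulo $\nu^{m+1}$.
\end{lemma}
\begin{proof}
If $\ast=\ast_w^T$ with $T$ as stated, then
\begin{equation}\label{E:T}
 T\circ x=L_x\circ T,\qquad T\circ y=R_y\circ T,\qquad T1=1.
\end{equation}
We solve (\ref{E:T}) by induction. Suppose that $T'=1+\ldots+\nu^{r-1}T_{r-1}$ is $I$-trivial and that
\[
 L_xT'-T'\circ x=\nu^rP+\ldots,\qquad R_yT'-T'\circ y=\nu^rQ+\ldots .
\]
Denote the left-hand sides by $\mathcal P$ and $\mathcal Q$. Since $[L_x,R_y]=0$, we have
\[
 \mathcal P\circ y-R_y\mathcal P=\mathcal Q\circ x-L_x\mathcal Q,
\]
whence $[P,y]=[Q,x]$. The operators $P$ and $Q$ take values in $I$ because $\ast$ is $I$-trivial. The equations for $T_r$ are $[T_r,x]=P$, $[T_r,y]=Q$, $T_r1=0$. By Lemma \ref{L:frame} they have a unique solution, and it takes values in $I$.

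Applying (\ref{E:T}) to $1$, we get $Tx=x$ and $Ty=y$. The product $\ast^{T^{-1}}$ is $I$-trivial and satisfies $L_x=x$, $R_y=y$. By Lemma \ref{L:model} it equals $\ast_w$, where
\begin{equation}\label{E:w}
 \nu\psi w=T^{-1}(y\ast x-x\ast y).
\end{equation}
The last statement is clear from the recursion.
\end{proof}

Let $\ast$ and $\ast'$ be $I$-trivial star products which agree modulo $\nu^{m+1}$, $m\geq0$. Associativity shows that $C'_{m+1}-C_{m+1}$ is a Hochschild cocycle, so its skew-symmetrization is a biderivation. This biderivation takes values in $I$ and therefore equals $u\{\cdot,\cdot\}$ for a unique $u\in\Rr$. We write
\[
 u=\delta_m(\ast',\ast).
\]
The function $\delta_m$ does not depend on the frame, and
\[
 \delta_m(\ast'',\ast)=\delta_m(\ast'',\ast')+\delta_m(\ast',\ast).
\]
It is unchanged if both products are transformed by the same $I$-trivial operator. It is also unchanged if one of them is transformed by an $I$-trivial operator congruent to $1$ modulo $\nu^{m+1}$, since this adds a symmetric term to $C_{m+1}$. Note that $\delta_0=0$, because all our products have the same bracket.

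\begin{lemma}\label{L:compare}
Let $\ast=\ast_w^T$ and $\ast'=\ast_{w'}^{T'}$ be as in Lemma \ref{L:normal}, and suppose that they agree modulo $\nu^{m+1}$. Then
\[
 w'-w\equiv\nu^m\delta_m(\ast',\ast)\pmod{\nu^{m+1}}.
\]
If $\delta_m(\ast',\ast)=0$, there is an $I$-trivial operator $S\equiv1\pmod{\nu^{m+1}}$ such that $\ast^S\equiv\ast'\pmod{\nu^{m+2}}$.
\end{lemma}
\begin{proof}
We have $T'\equiv T\pmod{\nu^{m+1}}$, and commutators are divisible by $\nu$. The first statement thus follows from (\ref{E:w}). If $\delta_m=0$, then $\ast_w\equiv\ast_{w'}\pmod{\nu^{m+2}}$ by Lemma \ref{L:model}, and we can take $S=T'T^{-1}$.
\end{proof}

\section{An invariant of a star product trivial on a divisor}\label{S:invariant}

In this section we attach to an $I$-trivial star product a formal function on the divisor $\psi=0$, which will detect $\delta_m$ modulo $I$.

Let $\ast$ be $I$-trivial. Then $I[[\nu]]$ is a two-sided ideal, and the quotient is $(\Rr/I)[[\nu]]$ with its usual commutative product. Choose $g\in I[[\nu]]$ whose leading term $g_0$ generates $I$. We have
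\[
 R_g=\psi\circ Q,\qquad L_g=\psi\circ Q',
\]
where $Q$ and $Q'$ are formal differential operators on $\Rr$ with the invertible leading term $g_0/\psi$. Therefore the operator $R_g^{-1}L_g$, which is defined where $\psi\neq0$, extends to the operator $\sigma=Q^{-1}Q'$ on $\Rr[[\nu]]$. It is characterized by the identity
\[
 g\ast a=\sigma(a)\ast g.
\]
Hence $\sigma$ is an automorphism of $\ast$ which fixes $g$ and preserves the ideal $I[[\nu]]=\Rr[[\nu]]\ast g$. It induces an automorphism $\bar\sigma$ of $(\Rr/I)[[\nu]]$.

Any other choice of $g$ has the form $e\ast g$ with $e$ invertible. This changes $\sigma$ by an inner automorphism and leaves $\bar\sigma$ unchanged. If $T$ is $I$-trivial, then the product $\ast^T$ and the element $Tg$ give the automorphism $T\sigma T^{-1}$, and so the same $\bar\sigma$.

Since $\bar\sigma\equiv1\pmod\nu$, we can define
\[
 v=\nu^{-1}\log\bar\sigma=v_0+\nu v_1+\ldots,
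\]
where the $v_r$ are derivations of $\Rr/I$. The derivation $v_0$ is induced by
\[
 V=\psi^{-1}\{\psi,\cdot\}=(\p_y\psi)\p_x-(\p_x\psi)\p_y .
\]

We say that the bracket is generic if the common zeros of $\psi,\p_x\psi,\p_y\psi$ have codimension at least three in $U\times\C^N$. This condition does not depend on the frame. It implies that the Koszul complex of $\p_x\psi,\p_y\psi$ over the Cohen--Macaulay ring $\Rr/I$ is exact in positive degrees. From the relation
\[
 v_r(x)\,\p_x\psi+v_r(y)\,\p_y\psi=0
\]
we then get $v_r=\lambda_rV$ with a unique $\lambda_r\in\Rr/I$. Thus, for a generic bracket, there is a unique $\lambda\in1+\nu(\Rr/I)[[\nu]]$ such that
\begin{equation}\label{E:lambda}
 v=\lambda V.
\end{equation}

For an arbitrary bracket (\ref{E:lambda}) does not determine $\lambda$. For instance, $V$ is annihilated by $x$ if $\psi=x^2$. We will define $\lambda$ by specialization from a generic family.

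Let $N=0$. An unfolding of $\ast$ consists of a generic bracket on some $\Oo(U)[t_1,\ldots,t_{N'}]$, with the ideal $\tilde I$, and an $\tilde I$-trivial star product, which specialize at $t=0$ to the given bracket and to $\ast$. Unfoldings exist. Indeed, write $\ast=\ast_w^T$ with $T=1+\psi E$, and take
\begin{equation}\label{E:unfold}
 \tilde\psi=\psi+t_1+t_2x+t_3y,\qquad\tilde T=1+\tilde\psi E,\qquad\tilde w=w.
\end{equation}
This bracket is generic, since the equations $\tilde\psi=\p_x\tilde\psi=\p_y\tilde\psi=0$ express $t_1,t_2,t_3$ as functions on $U$. We define
\[
 \lambda(\ast)\in1+\nu(\Oo(U)/I)[[\nu]]
\]
as the value at $t=0$ of the function (\ref{E:lambda}) of an unfolding.

\begin{theorem}\label{T:lambda}
The formal function $\lambda(\ast)$ depends neither on the unfolding nor on the frame, and is compatible with restriction to smaller charts. We have $\lambda(\ast^T)=\lambda(\ast)$ for every $I$-trivial operator $T$. If $\ast$ and $\ast'$ agree modulo $\nu^{m+1}$, then
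\begin{equation}\label{E:change}
 \lambda(\ast')-\lambda(\ast)\equiv\nu^m\,\delta_m(\ast',\ast)\pmod{\nu^{m+1}}
\end{equation}
in $(\Oo(U)/I)[[\nu]]$.
\end{theorem}
\begin{proof}
Consider two unfoldings with independent sets of parameters $t$ and $t'$. By Lemma \ref{L:normal}, applied in one frame, they are given by the data $\psi^{(j)}$, $w^{(j)}$, and $1+\psi^{(j)}E^{(j)}$, $j=1,2$. By uniqueness, both sets of data specialize to $\psi,w,E$. Define a third unfolding, with the parameters $t,t',s_1,s_2,s_3$, by
\begin{gather*}
 \tilde\psi=\psi^{(1)}+\psi^{(2)}-\psi+s_1+s_2x+s_3y,\\
 \tilde w=w^{(1)}+w^{(2)}-w,\qquad
 \tilde T=1+\tilde\psi\,(E^{(1)}+E^{(2)}-E).
\end{gather*}
It is generic for the same reason as (\ref{E:unfold}). It specializes to the first unfolding at $s=0$, $t'=0$, and to the second at $s=0$, $t=0$. The derivations $v$ and $V$ specialize accordingly. By the uniqueness in (\ref{E:lambda}), so does $\lambda$. Hence the two unfoldings give the same $\lambda(\ast)$.

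The notion of an unfolding involves no frame and is stable under restriction, which proves the first statement. An $I$-trivial operator $1+\psi E$ lifts to the $\tilde I$-trivial operator $1+\tilde\psi E$, and the latter does not change $\bar\sigma$. This proves the second statement.

To prove (\ref{E:change}), put $u=\delta_m(\ast',\ast)$. By the second statement and Lemma \ref{L:compare}, we may assume that $\ast=\ast_w$ and $\ast'=\ast_{w'}$, where $w'-w\equiv\nu^mu\pmod{\nu^{m+1}}$. Unfold both products by (\ref{E:unfold}). The unfolded products agree modulo $\nu^{m+1}$, and by Lemma \ref{L:compare} they have the same $\delta_m=u$. For either of them, taking $g=\tilde\psi$, we have
\[
 \tilde\psi\ast a-a\ast\tilde\psi=\tilde\psi\,Q(\sigma a-a).
\]
The two left-hand sides differ by $\nu^{m+1}u\{\tilde\psi,a\}$ modulo $\nu^{m+2}$. The two operators $Q$ have the leading term $1$ and agree modulo $\nu^{m+1}$, while $\sigma a-a$ is divisible by $\nu$. Therefore the automorphisms differ by $\nu^{m+1}uV$ modulo $\nu^{m+2}$, and the derivations $v$ differ by $\nu^muV$ modulo $\nu^{m+1}$. Now (\ref{E:change}) follows from (\ref{E:lambda}) on setting $t=0$.
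\end{proof}

\section{Star products on a resolution of singularities}\label{S:global}

Let $Y$ be a smooth irreducible surface with a nonzero bivector field $\pi$. Denote by $\omega_Y$ and $\Theta_Y$ its canonical and tangent sheaves. Contraction with $\pi$ maps $\omega_Y$ isomorphically onto the ideal sheaf $I$ of the divisor $D$ of zeros of $\pi$. Thus
\begin{equation}\label{E:iso}
 I\cong\omega_Y,\qquad I\otimes\Theta_Y\cong\Omega^1_Y .
\end{equation}
Fix a finite cover of $Y$ by charts $U_i$ with frames. It computes the cohomology of coherent sheaves.

\begin{theorem}\label{T:glue}
Suppose that $H^1(Y,\omega_Y)=0$ and $H^2(Y,\Omega^1_Y)=0$. Then there are $I$-trivial star products $\ast_i$ on $U_i$ and $I$-trivial operators $T_{ij}$ on $U_i\cap U_j$ such that
\begin{equation}\label{E:glue}
 \ast_j^{T_{ij}}=\ast_i,\qquad T_{ij}T_{jk}=T_{ik}.
\end{equation}
\end{theorem}
\begin{proof}
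We will take $\ast_i=\ast_{w^i}$ in the frame of $U_i$. Suppose that $w^i$ and $T_{ij}$ have been chosen so that (\ref{E:glue}) holds modulo $\nu^{m+1}$ and $\lambda(\ast_i)\equiv1\pmod{\nu^m}$. For $m=0$ take $w^i=1$ and $T_{ij}=1$. We pass from $m$ to $m+1$ in three steps, which change $\ast_i$ and $T_{ij}$ only by terms divisible by $\nu^{m+1}$. For $m=0$ the first two steps are not needed, since $\lambda\equiv1\pmod\nu$ and $\delta_0=0$.

First, by Lemma \ref{L:compare} and (\ref{E:change}), adding $\nu^ma_i$ to $w^i$ changes $\lambda(\ast_i)$ by $\nu^ma_i$ modulo $\nu^{m+1}$. The chart $U_i$ is affine, so we can choose $a_i\in\Oo(U_i)$ such that
\begin{equation}\label{E:normalize}
 \lambda(\ast_i)\equiv1\pmod{\nu^{m+1}}.
\end{equation}

Second, put
\[
 u_{ij}=\delta_m\big(\ast_j^{T_{ij}},\ast_i\big).
\]
Since $T_{ij}T_{jk}\equiv T_{ik}\pmod{\nu^{m+1}}$, the properties of $\delta_m$ listed in Section~\ref{S:frames} give $u_{ik}=u_{ij}+u_{jk}$. By Theorem \ref{T:lambda} and (\ref{E:normalize}), both products in the definition of $u_{ij}$ have $\lambda\equiv1\pmod{\nu^{m+1}}$. Hence $u_{ij}$ is a section of $I$. We have $H^1(Y,I)=0$ by (\ref{E:iso}), so $u_{ij}=u_i-u_j$ with $u_i\in I(U_i)$. Adding $\nu^mu_i$ to $w^i$, we make all $u_{ij}$ vanish. This preserves (\ref{E:normalize}), because $u_i$ lies in $I$.

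Third, by Lemma \ref{L:compare} we can now correct $T_{ij}$ so that the first equation of (\ref{E:glue}) holds modulo $\nu^{m+2}$. Then the operator
\[
 T_{ij}T_{jk}T_{ik}^{-1}=1+\nu^{m+1}E_{ijk}+\ldots
\]
preserves $\ast_i$ modulo $\nu^{m+2}$. It follows that $E_{ijk}$ is a derivation with values in $I$. These derivations form a \v Cech $2$-cocycle of $I\otimes\Theta_Y$. By (\ref{E:iso}) we can write $E_{ijk}=E_{ij}+E_{jk}-E_{ik}$, where the $E_{ij}$ are sections of $I\otimes\Theta_Y$. Replace $T_{ij}$ with $(1-\nu^{m+1}E_{ij})T_{ij}$. Both equations of (\ref{E:glue}) now hold modulo $\nu^{m+2}$.

This completes the induction, and the resulting sequences converge $\nu$-adically.
\end{proof}

Without the normalization (\ref{E:normalize}), the cocycle $u_{ij}$ would only define a class in $H^1(Y,\Oo_Y)$, a space which is nonzero in Example 1.

We now apply Theorem \ref{T:glue} to singular surfaces. Let $X$ be a normal irreducible affine surface with a nonzero Poisson bracket on $A=\Oo(X)$, and let $Y\to X$ be its minimal resolution. The bracket defines a rational bivector field $\pi$ on $Y$, which is regular off the exceptional curves.

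We recall why $\pi$ is regular everywhere. Write its divisor as $D=D'+F^+-F^-$, where $D'$ is effective and has no exceptional components, and $F^\pm$ are effective exceptional divisors with no common component. Minimality means that the canonical class has nonnegative degree on each exceptional curve. Since $D$ is anticanonical, $D\cdot F^-\leq0$. The intersection form on the exceptional curves is negative definite \cite{Mu}, so $F^-\neq0$ would give $D\cdot F^-\geq-F^-\cdot F^->0$. Thus $F^-=0$.

Since $X$ is normal, $\Oo(Y)=A$. Denote by ${\mathfrak a}=H^0(Y,I)$ the ideal of the functions in $A$ which vanish on the divisor $D$.

\begin{theorem}\label{T:main}
Every Poisson bracket on a normal affine surface admits a deformation quantization. For a nonzero bracket on an irreducible surface it can be chosen so that all $C_r$, $r\geq1$, take values in ${\mathfrak a}$.
\end{theorem}
\begin{proof}
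A normal surface is the disjoint union of its components, and the zero bracket is quantized by the pointwise product. We may thus use the notation introduced above.

The Grauert--Riemenschneider theorem \cite{GR} states that the higher direct images of the canonical sheaf under a resolution of singularities vanish. Since $X$ is affine, it gives $H^1(Y,\omega_Y)=0$. The fibers of $Y\to X$ have dimension at most one, so $H^2$ of every coherent sheaf on $Y$ vanishes. Thus Theorem \ref{T:glue} applies. Let $\mathcal A$ be the algebra of the families
\[
 f_i\in\Oo(U_i)[[\nu]],\qquad T_{ij}f_j=f_i,
\]
with the products $\ast_i$.

We claim that each $f\in A$ lifts to an element of $\mathcal A$ with $f_i-f\in\nu I(U_i)[[\nu]]$. Start with $f_i=f$ and suppose that
\[
 T_{ij}f_j-f_i=\nu^ma_{ij}+\ldots,\qquad m\geq1.
\]
By (\ref{E:glue}) the functions $a_{ij}$ form a cocycle. They are sections of $I$, because the $T_{ij}$ are $I$-trivial. Hence $a_{ij}=a_i-a_j$ with $a_i\in I(U_i)$. Adding $\nu^ma_i$ to $f_i$ removes the error at the order $m$, and the claim follows by induction.

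Choose such lifts on a basis of $A$ containing $1$, lifting $1$ to itself. They define a $\C[[\nu]]$-linear map $\ell:A[[\nu]]\to\mathcal A$. The lowest order term of any nonzero element of $\mathcal A$ is a global function on $Y$, that is, an element of $A$. Therefore $\ell$ is bijective, and
\[
 f\ast g=\ell^{-1}(\ell f\cdot\ell g)
\]
is a deformation quantization of $A$.

Finally, reduction modulo $I$ is a homomorphism from $\mathcal A$ to the commutative algebra $\Oo(D)[[\nu]]$. Its composition with $\ell$ is the usual restriction to $D$. It follows that $f\ast g-fg\in{\mathfrak a}[[\nu]]$.
\end{proof}

The second statement of Theorem \ref{T:main} allows us to treat some surfaces which are not normal, for example the Cohen--Macaulay surfaces with normal crossings in codimension one.

\begin{theorem}\label{T:semi}
Every Poisson bracket on a reduced seminormal Cohen--Macaulay affine scheme of finite type over $\C$ and of pure dimension two admits a deformation quantization.
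\end{theorem}
\begin{proof}
Let $B$ be the algebra of functions, $A$ its normalization, and ${\mathfrak c}=\{a\in A:aA\subset B\}$ the conductor. We use two known facts. The bracket extends to $A$ \cite{Kal}, and the conductor of a seminormal ring is a radical ideal of $A$ \cite{T}. Quantize each component of $A$ by Theorem \ref{T:main}, and let ${\mathfrak a}$ be the direct sum of the corresponding ideals. On a component with the zero bracket we use the pointwise product and the zero ideal. It suffices to show that ${\mathfrak a}\subset B$, since then $B[[\nu]]$ is a subalgebra.

Let $\Gamma$ be a curve in the zero set of ${\mathfrak c}$, with a local equation $s$ near its general point. For $b\in B$ the derivation $\{b,\cdot\}$ preserves $A$ and $B$. Hence it preserves ${\mathfrak c}$ and its minimal primes, so $\{b,s\}$ vanishes on $\Gamma$. The normalization map is finite, so we can choose $b$ nonconstant on $\Gamma$. Then $b,s$ is a frame near a general point of $\Gamma$, and the bracket vanishes on $\Gamma$.

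Thus every $a\in{\mathfrak a}$ vanishes on all such curves. Since ${\mathfrak c}$ is radical, $a$ belongs to the localization of $B$ at each prime of height one. Since $B$ is Cohen--Macaulay, $a\in B$.
\end{proof}

\section{A reduced surface which admits no quantization}\label{S:counter}

In this section we prove Theorem \ref{T:counter}. As in \cite{M}, the obstruction comes from the rigidity of a semisimple Lie algebra of functions.

\begin{proof}[Proof of Theorem \ref{T:counter}]
Let $A$ be the algebra from Example 2. The quadratic forms on its two components span a Lie subalgebra $\g=\g_1\oplus\g_2$ with $\g_j\cong{\mathfrak{sl}}_2$. As a $\g$-module, $A$ is the direct sum of the irreducible modules with the highest weights
\begin{equation}\label{E:weights}
 (0,0),\qquad(k,0),\qquad(0,k),\qquad k\geq2,
\end{equation}
each occurring once.

Assume that $A$ has a deformation quantization. The bracket $\nu^{-1}[\cdot,\cdot]$ makes $A[[\nu]]$ a Lie algebra which reduces to $A$ modulo $\nu$. By Whitehead's lemmas, the embedding of $\g$ into $A$ lifts order by order to a homomorphism into $A[[\nu]]$, and each finite-dimensional submodule of $A$ lifts to a submodule of $A[[\nu]]$.

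Now invert $\nu$, divide the lift of $\g$ by $\nu$, and write the product as juxtaposition. We obtain an associative algebra over $\C((\nu))$ with two commuting triples $e,h,f$ and $e',h',f'$, where
\[
 [h,e]=2e,\qquad[h,f]=-2f,\qquad[e,f]=h,
\]
and likewise for the second triple. Looking at lowest order terms, we see that a nonzero highest weight vector for the adjoint action has one of the weights (\ref{E:weights}), and that the invariants are the scalars.

The Casimir element $\Delta=h^2-2h+4ef$ is invariant, so it is a scalar. The element $ee'$ is a highest weight vector of weight $(2,2)$, so it vanishes. Taking commutators with $f$, we get $he'=fe'=0$. Hence $\Delta e'=0$ and $\Delta=0$.

Let $z\neq0$ be a highest weight vector of weight $(3,0)$, and put $z_1=[f,z]$ and $z_2=[f,z_1]$. Then $[e,z_1]=3z$ and $[e,z_2]=4z_1$. It follows that
\[
 b=ez_2+2hz_1-6fz
\]
is a highest weight vector of weight $(1,0)$, so $b=0$. The equation $[\Delta,z]=0$ reads
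\begin{equation}\label{E:z}
 4ez_1=(15-6h)z .
\end{equation}
Its commutator with $f$ is $4ez_2=15z_1-2hz_1-12fz$. Therefore
\[
 4b=(15+6h)z_1-36fz .
\]
Multiplying this on the left by $4e$ and using $eh=(h-2)e$ and (\ref{E:z}), we obtain
\[
 16\,eb=(3+6h)(15-6h)z-144\,efz=(45-36\Delta)z .
\]
Since $b=0$ and $\Delta=0$, this gives $z=0$, which is a contradiction.
\end{proof}

\end{document}
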